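# Double shuffle implies the pentagon equation in pro-$p$ groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, the pro-$p$ Grothendieck–Teichmüller, double shuffle and Kashiwara–Vergne groups coincide. In the pro-$p$ setting, the regularized double shuffle relations therefore imply the pentagon, hexagon and duality relations. The proof interprets the leading term of the pentagon defect as a $p$-adic measure on closed curves in a pair of pants, and shows that this measure is supported on the boundary curves. The corresponding conjecture over $\mathbb Q$ is reduced to an integrality statement, but is not proved.

## 1. Introduction

Markarian [M1], like Brown, Carr and Schneps [BCS], conjectures that the geometric relations among periods of $\mathcal M_{0,n}$ amount to the regularized double shuffle relations of [IKZ, Ra]. The basic test is whether double shuffle implies Drinfeld's pentagon equation, which comes from $\mathcal M_{0,5}$. This test is now the central one: by the recent proof of the Deligne–Drinfeld conjecture [O, W], together with [Br], the associator relations account for all motivic relations among multiple zeta values.

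**Previous results.** There are inclusions
$$\mathrm{GT}\subset\mathrm{DMR}\subset\mathrm{KV}$$
between the Grothendieck–Teichmüller, double shuffle and Kashiwara–Vergne groups. The first is due to Furusho [Fu]. The second is due to Schneps, Enriquez–Furusho and Kawamura (see [Sc, EF2, KM]). The composite was constructed earlier in [AT, AET].

Both inclusions are conjectured to be equalities. The two larger groups have been related to truncations of the pentagon equation [Ku, M2, Ren]. To my knowledge, no reverse inclusion was known in either the pro-unipotent or the pro-$p$ setting. Even the deduction of duality from double shuffle is treated as open in [KM].

**The three groups.** Fix a prime $p$. Let $F$ be the free pro-$p$ group on $x,y$, let $F'$ be its closed commutator subgroup, and put $z=(xy)^{-1}$. A pair $(\lambda,f)\in\mathbb Z_p^\times\times F'$ defines an automorphism
$$\phi_{\lambda,f}:\quad x\mapsto fx^\lambda f^{-1},\qquad y\mapsto y^\lambda ,$$
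and pairs are composed as automorphisms. Fix a rational Drinfeld associator $\Phi(e_0,e_1)$ with coupling constant $1$, and put
$$\Phi_f=f(\Phi e^{e_0}\Phi^{-1},e^{e_1})\,\Phi\ \in\ \mathbb Q_p\langle\!\langle e_0,e_1\rangle\!\rangle .$$

* $\mathrm{GT}_p$ is Drinfeld's pro-$p$ group [Dr]. For its elements, $\Phi_f$ is an associator with coupling constant $\lambda$. When $\lambda=1$, its defining equations are
$$f(x,y)f(y,x)=1,\tag{I}$$
$$f(z,x)f(y,z)f(x,y)=1,\tag{II}$$
$$f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23}).\tag{III}$$
The pentagon equation (III) is taken in the pro-$p$ pure braid group $P_4$.
* $\mathrm{DMR}_p$ consists of the pairs for which $\Phi_f$ satisfies the regularized double shuffle relations, with $e_0e_1$-coefficient $\lambda^2/24$. That is, $\Phi_f$ lies in Racinet's set $\mathsf{DMR}_\lambda(\mathbb Q_p)$. This is the pro-$p$ form of the Betti double shuffle group of Enriquez and Furusho [EF1].
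* $\mathrm{KV}_p$ consists of the pairs for which $\phi_{\lambda,f}(xy)$ is conjugate to $(xy)^\lambda$ and the Jacobian (§2) has the form
$$j(\phi_{\lambda,f})=h_1(x)+h_2(y)+h_3(xy).$$
Here each $h_i(g)$ is a power series in $\log g$. These are the equations of [AET, §2.2], imposed on outer automorphisms of $F$, with arbitrary $\lambda$.

**Theorem A.** *For every prime $p$, $\ \mathrm{GT}_p=\mathrm{DMR}_p=\mathrm{KV}_p$.*

In particular, if $(\lambda,f)\in\mathrm{DMR}_p$, then $\Phi_f$ is an associator and satisfies the duality relation.

**Corollary.** *Let $\mathfrak d_p$ be the $\mathbb Q_p$-span of the leading terms of the series $f-1$, for $(1,f)\in\mathrm{DMR}_p$. Then $\mathfrak d_p=\mathfrak{grt}_1\otimes\mathbb Q_p$, the free Lie algebra on one generator in each odd degree $\ge3$.*

*Proof.* Theorem A gives $\mathfrak d_p\subset\mathfrak{grt}_1\otimes\mathbb Q_p$. The leading terms of Galois elements already span a free Lie algebra on one generator in each odd degree $\geq 3$ [HM, Br]. By [O], $\mathfrak{grt}_1$ has the same graded dimensions. ∎

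**What is not proved.** I do not prove that Racinet's graded Lie algebra $\mathfrak{dmr}_0$ equals $\mathfrak{grt}_1$, nor the conjectures of [M1, BCS] over $\mathbb Q$. By the Corollary, $\mathfrak{dmr}_0=\mathfrak{grt}_1$ is equivalent to the following statement for any one prime $p$: the leading terms of pro-$p$ solutions span $\mathfrak{dmr}_0\otimes\mathbb Q_p$. Our proof localizes measures on clopen sets, an operation that is unavailable in the pro-unipotent completion. Theorem A itself does not use [O].

**Method.** An element of $\mathrm{KV}_p$ acts on a four-holed sphere in three ways, one for each of three pants decompositions. This cabling construction comes from [AT, AET]. The Jacobian condition makes the three actions agree to first order around one hole. The main new ingredient, Theorem B, shows that they then agree exactly. It uses the homotopy intersection pairing, in the algebraic form of [MT]. The idea of detecting simple curves through such a pairing in a pro-$p$ completion appears in [BZ].

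## 2. Preliminaries

All subgroups are closed and all maps are continuous. We write ${}^bg=\operatorname{Ad}(b)g=bgb^{-1}$.

For a profinite set $Y$, let $M(Y)=\mathbb Z_p[[Y]]$ be the module of $\mathbb Z_p$-valued measures. Point masses are written in square brackets.

Let $F_n$ be the free pro-$p$ group on $X_1,\dots,X_n$. We have
$$\mathbb Z_p[[F_n]]=\mathbb Z_p\langle\!\langle X_i-1\rangle\!\rangle\ \subset\ U_n:=\mathbb Q_p\langle\!\langle X_i-1\rangle\!\rangle .$$
The group-like elements of $U_n$ form the Malcev completion $F_n(\mathbb Q_p)$. For $F=F_2$ we write $U=U_2$ and $R=\mathbb Z_p[[F]]$, with augmentation ideal $I\subset R$.

An element of $F$ is *peripheral* if it is conjugate to $c^s$ with $c\in\{x,y,xy\}$ and $s\in\mathbb Z_p$. We use three facts; see [RZ] for background.

**(F1)** The centralizer of a nontrivial element of $F_n$ is procyclic. In particular, if ${}^gc^s=c'^{s'}\ne1$ with $c,c'\in\{x,y,xy\}$, then $c=c'$, $s=s'$ and $g\in\langle c\rangle$.

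**(F2)** We have $I=(x-1)R\oplus(xy-1)R$, a free right module on these two generators. Let $F$ act on $F^k$ by diagonal left translation, so that $M(F^k)\cong R\,\widehat\otimes\,M(F^{k-1})$. Then $(1-x)\mu+x(1-y)\mu'=0$ implies $\mu=\mu'=0$.

**(F3)** Elements of $F$ that are conjugate in $U^\times$ are conjugate in $F$. Indeed, $R/\overline{[R,R]}$ is a product of copies of $\mathbb Z_p$ indexed by cyclic words, so it embeds in $U/\overline{[U,U]}$. The two elements are therefore conjugate in every finite quotient of $F$, and compactness finishes the argument.

### The Jacobian

Let $\mathfrak C_n$ be the quotient of $U_n/\overline{[U_n,U_n]}$ by the span of $1,\log X_1,\dots,\log X_n$. For an invertible matrix $P$ over $U_n$ with constant term $P_0$, put
$$\operatorname{ld}P=\operatorname{tr}\log(P_0^{-1}P)\in\mathfrak C_n .$$
This is a homomorphism, by the Campbell–Hausdorff formula. It vanishes on triangular matrices whose diagonal entries are group-like up to sign.

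Define Fox derivatives by $g-1=\sum_k(\partial_kg)(X_k-1)$. For an automorphism $\alpha$ of $F_n(\mathbb Q_p)$, put $j(\alpha)=\operatorname{ld}(\partial_k\alpha(X_i))_{i,k}$. The chain rule gives
$$j(\alpha\beta)=j(\alpha)+\alpha\, j(\beta).\tag{1}$$

The cocycle $j$ vanishes on elementary Nielsen moves. It therefore vanishes on automorphisms of the discrete free group and on their limits, and it can be computed in any basis of the discrete free group. By Zariski density it also vanishes on all inner automorphisms.

On automorphisms that conjugate each generator, $j$ is the Jacobian of [AT, AET] modulo linear terms, up to left/right conventions. Indeed, both cocycles integrate the trace of the Jacobian matrix of a derivation. The change of coordinates from $X_i-1$ to $\log X_i$ contributes the coboundary of a sum of series in single generators, and this coboundary is zero.

### Reduction to $\lambda=1$

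Furusho's theorem that associators satisfy double shuffle gives $\mathrm{GT}_p\subset\mathrm{DMR}_p$.

We recall why $\mathrm{DMR}_p\subset\mathrm{KV}_p$. Identify $e_0=\log x$ and $e_1=\log y$. Let $\mathcal P\subset\mathfrak C_2$ consist of the sums of a series in $e_0$, a series in $e_1$ and a series in $e_0+e_1$. Define
$$\theta:\quad x\mapsto\Phi e^{e_0}\Phi^{-1},\qquad y\mapsto e^{e_1}.$$
Up to an inner automorphism, this is the Kashiwara–Vergne solution of [AET, Theorem 2.1]. So $\theta(xy)$ is conjugate to $e^{e_0+e_1}$, and $j(\theta)\in\mathcal P$.

For $(\lambda,f)\in\mathrm{DMR}_p$, Racinet's torsor theorem [Ra] gives $\theta\phi_{\lambda,f}=\delta\theta$, where
$$\delta:\ e_0\mapsto\lambda\, ge_0g^{-1},\quad e_1\mapsto\lambda e_1,\qquad g\in\mathsf{DMR}_0(\mathbb Q_p).$$
The inclusion $\mathfrak{dmr}_0\subset\mathfrak{krv}_2$ of [Sc, EF2] says that $\delta(e_0+e_1)$ is conjugate to $\lambda(e_0+e_1)$ and that $j(\delta)\in\mathcal P$. Now (1) and (F3) give $(\lambda,f)\in\mathrm{KV}_p$.

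By (1), $\mathrm{KV}_p$ is closed under composition. The map $\lambda:\mathrm{GT}_p\to\mathbb Z_p^\times$ is onto, since on Galois elements it is the cyclotomic character [Dr, Ih]. **It therefore suffices to prove (I)–(III) for $(1,f)\in\mathrm{KV}_p$.**

## 3. The four-holed sphere

Let $G=F_3$, with ordered basis $(x,t,y)$, and put $w=xty$. Let $L$ be the normal closure of $t$. Then $G=L\rtimes F$, and $L$ is the free pro-$p$ group on the profinite set $\{gtg^{-1}:g\in F\}$. The Magnus expansion $gtg^{-1}\mapsto1+[g]$ is an isomorphism
$$\mathbb Z_p[[L]]\cong\prod_{k\ge0}M(F^k),$$
where the product on the right is concatenation of tuples.

For $u\in L$, let $u^{(k)}\in M(F^k)$ be its component of degree $k$. Let $L_k$ be the subgroup on which the components of degrees $1,\dots,k-1$ vanish. The $L_k$ are characteristic in $L$ and have trivial intersection. Conjugation by $F$ acts on measures by left translation.

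An automorphism $\alpha$ of $G$ is *special* if $\alpha(w)=w$ and
$$\alpha(x)={}^{u_x}x,\qquad\alpha(t)={}^ut,\qquad\alpha(y)={}^{u_y}y$$
for some $u_x,u,u_y\in G$. It has *order $\ge m$* if one can choose $u_x,u_y\in L$ and $u\in L_m$.

Define two Dehn twists:

* $A$ conjugates $x$ and $t$ by $(xt)^{-1}$ and fixes $y$.
* $B$ conjugates $t$ and $y$ by $(ty)^{-1}$ and fixes $x$.

**Theorem B.** *Let $\alpha_1,\alpha_2$ be special automorphisms of order $\ge2$ such that*
$$A\alpha_1B\alpha_2=\alpha_1\alpha_2AB.\tag{2}$$
*Suppose both become the identity on setting $x=1$, and $\alpha_1$ becomes the identity on setting $y=1$. Then $\alpha_1=\alpha_2=\mathrm{id}$.*

We prove this in §5. First we describe the action of the twists.

Let $b\mapsto T_b$ be the homomorphism $F\to\operatorname{Aut}G$ with $T_x=A$ and $T_y=B$. The automorphism $T_b$ is trivial on $G/L$. It acts on $L_k/L_{k+1}\subset M(F^k)$ by right translation by $b^{-1}$. In particular, $T$ is injective.

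For $g,h\in F$ put
$$\eta(g,h)=\big(T_h^{-1}(g)\,g^{-1}\big)^{(1)}\in R .$$
Directly from the definition,
$$\eta(gg',h)=\eta(g,h)+g\,\eta(g',h),\qquad\eta(g,hh')=\eta(g,h)\,h'+\eta(g,h').$$
So $\eta(g,h)=\langle g-1,h-1\rangle$ for a pairing on $I\times I$ that is left $R$-linear in the first argument and right $R$-linear in the second. This is the homotopy intersection pairing of the pair of pants. One computes
$$\eta(x,x)=x(1-x),\quad\eta(y,y)=1-y,\quad\eta(x,y)=\eta(y,x)=0,\quad\eta(xy,xy)=x(1-xy).\tag{3}$$
In particular, $\eta$ takes values in $I$.

We also need the action based at the hole $t$. Let $b\mapsto S_b$ be the homomorphism with $S_x=\operatorname{Ad}(xt)A$ and $S_y=\operatorname{Ad}(ty)B$. Then $S_b$ fixes $t$ and induces $\operatorname{Ad}(b)$ on $G/L$. Moreover, $S_b=\operatorname{Ad}(v_b)T_b$, where $v_b=bl_b$ with $l_b\in L$. For $b,g\in F$ put
$$\omega(b,g)=\big(S_b(g)\,({}^bg)^{-1}\big)^{(1)}=b\big(\eta(g,b^{-1})+(1-g)\,l_b^{(1)}\big).$$
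The first expression gives
$$\omega(bb',g)={}^b\omega(b',g)+\omega(b,{}^{b'}g),\tag{4}$$
and the second gives, for $\gamma\in F$ and $s\in\mathbb Z_p$,
$$\omega(\gamma^{-1},\gamma^s)\equiv s\,\eta(\gamma,\gamma)\pmod{(\gamma-1)R}.\tag{5}$$

In the Magnus expansion,
$$S_b[g]=[{}^bg]+\omega(b,g)\otimes[{}^bg]-[{}^bg]\otimes\omega(b,g)+(\text{degree}\ge3).$$
Therefore, for $\mu\in M(F^m)$,
$$S_b\,\mu=\operatorname{Ad}(b)\mu+\sum_{i=1}^{m+1}\kappa_i(b)\mu+(\text{degree}\ge m+2).\tag{6}$$
Here, with the convention $g_0=g_{m+1}=1$,
$$\kappa_i(b)[g_1,\dots,g_m]=[{}^bg_1,\dots,{}^bg_{i-1}]\otimes\big(\omega(b,g_i)-\omega(b,g_{i-1})\big)\otimes[{}^bg_i,\dots,{}^bg_m].$$

## 4. Non-peripheral curves intersect themselves

**Proposition 1.** *Let $\gamma\in F$ and $J_\gamma=(\gamma-1)U+U(\gamma-1)$. If $\eta(\gamma,\gamma)\in J_\gamma$, then $\gamma$ is peripheral.*

Let $\mathcal U=\mathbb Q_p\langle X,Y\rangle$ be the associated graded algebra of $U$, where $X,Y$ are the classes of $x-1,y-1$.

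**Lemma 2.** *Let $d\in\mathcal U$ be a homogeneous Lie polynomial of degree $\ge2$, and let $C\neq0$ be homogeneous of degree one.*

*(a) If $d\in C\mathcal U$ or $d\in\mathcal UC$, then $d=0$.*

*(b) If $d\in C\mathcal U+\mathcal UC$, then $d=[C,q]$ for a Lie polynomial $q$.*

*Proof.* Complete $C$ to a basis $C,D$. We may assume that $d$ has a fixed degree $k\ge1$ in $D$. Encode $C^{n_0}DC^{n_1}\cdots DC^{n_k}$ as $s_0^{n_0}\cdots s_k^{n_k}$. Adding a scalar to $C$ does not change $d$, so the polynomial encoding $d$ is invariant under simultaneous translation of the $s_i$.

In (a), this polynomial vanishes on $s_0=0$ or on $s_k=0$. Hence it vanishes everywhere.

In (b), it vanishes on $s_0=s_k=0$, and hence on $s_0=s_k$. Dividing by $s_0-s_k$ gives $d=[C,q]$, with $q$ of degree $k$ in $D$. The element $\Delta q-q\otimes1-1\otimes q$ commutes with $\Delta C$. On each component of $\mathcal U\otimes\mathcal U$ of positive total $D$-degree, $\operatorname{ad}\Delta C$ is multiplication by a nonzero linear form, so it is injective. Thus $q$ is primitive, that is, a Lie polynomial. ∎

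*Proof of Proposition 1.* The pairing extends to the augmentation ideal of $U$. By (3), its leading part is $-\rho$, where
$$\rho(uX,Xv)=uXv,\qquad\rho(uY,Yv)=uYv,\qquad\rho(uX,Yv)=\rho(uY,Xv)=0 .$$
Assume $\gamma\ne1$. The leading term $\ell$ of $\gamma-1$ is a Lie polynomial, say of degree $n$.

*The case $n\ge2$ is impossible.* Write $-\eta(\gamma,\gamma)=(\gamma-1)u+v(\gamma-1)$. After moving a scalar from $u$ to $v$, we may assume $u$ has no constant term. The left side has no terms of degree below $2n-1$.

Suppose the least degree $k$ occurring in $u$ or $v$ is less than $n-1$. Then $\ell u_k=-v_k\ell\neq0$, so $k\geq1$. Comparing lexicographically least monomials shows that the least monomial of $\ell$ has a proper nonempty prefix which is also a suffix. But that monomial is a Lyndon word [Re, Chapter 5], and Lyndon words have no such prefix.

Hence $\rho(\ell,\ell)=\ell u'+v'\ell$ with $u',v'$ of degree $n-1$. Write
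$$\ell=\ell_XX+\ell_YY=X\ell^X+Y\ell^Y .$$
In $\mathcal U_{2n-1}=\mathcal U_n\otimes\mathcal U_{n-1}$, the equation becomes
$$(\ell_X-v')X\otimes\ell^X+(\ell_Y-v')Y\otimes\ell^Y=\ell\otimes u'.$$
By Lemma 2(a), $\ell^X$ and $\ell^Y$ are linearly independent. So $(\ell_X-v')X$ and $(\ell_Y-v')Y$ are scalar multiples of $\ell$, and both vanish by Lemma 2(a). Then $\ell=v'(X+Y)$, again contradicting Lemma 2(a).

*The case $n=1$.* Write $\ell=s_1X+s_2Y$. In degree one, the hypothesis says that $s_1^2X+s_2^2Y$ is proportional to $\ell$. Thus $\ell=sC$ with $0\neq s\in\mathbb Z_p$ and $C\in\{X,Y,X+Y\}$. Let $c\in\{x,y,xy\}$ correspond to $C$.

The hypothesis is invariant under conjugation in $F(\mathbb Q_p)$. Indeed, for $\gamma'={}^g\gamma$,
$$\gamma'-1=g(\gamma-1)-(\gamma'-1)(g-1)=(\gamma-1)g^{-1}-(g^{-1}-1)(\gamma'-1).$$
So $\eta(\gamma',\gamma')\equiv{}^g\eta(\gamma,\gamma)$ modulo $J_{\gamma'}={}^gJ_\gamma$.

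Suppose that, after conjugation, $\gamma=c^s+d+O(k+1)$, where $d$ is a Lie polynomial of degree $k\ge2$ and $O(k+1)$ denotes terms of higher degree. By (3), $-\eta(c^s,c^s)=v(c^s-1)$ for some $v$ with constant term $s$. Hence
$$-\eta(\gamma,\gamma)=v(\gamma-1)+s\big(\rho(C,d)+\rho(d,C)-d\big)+O(k+1).$$
The element $\gamma-1$ can be taken as one of two free topological generators of $U$. So the leading terms of elements of $J_\gamma$ lie in $C\mathcal U+\mathcal UC$.

If $C$ is $X$ or $Y$, both $\rho$-terms lie in this subspace. If $C=X+Y$, both equal $d$. In every case $d\in C\mathcal U+\mathcal UC$, so $d=[C,q]$ by Lemma 2(b). Conjugating $\gamma$ by $\exp(q(\log x,\log y)/s)$ removes $d$.

These conjugations converge as $k\to\infty$. Thus $\gamma$ is conjugate to $c^s$ in $F(\mathbb Q_p)$, and hence in $F$ by (F3). ∎

## 5. Proof of Theorem B

Call a tuple in $F$ *collinear* if it lies in a left coset of a procyclic subgroup. This is a closed condition, invariant under left and right translation. By (F1), if a collinear tuple has two distinct entries in a maximal procyclic subgroup $Z$, then all its entries lie in $Z$.

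**Lemma 3.** *Let $\alpha$ be special of order $\ge m\ge1$, and put $\pi=u^{(m)}$.*

*(a) We have $u_x,u_y\in L_{m+1}$, and $\alpha$ is the identity modulo $L_{m+1}$.*

*(b) The measure $\pi$ is invariant under $r(g_1,\dots,g_m)=(g_1^{-1}g_2,\dots,g_1^{-1}g_m,g_1^{-1})$.*

*(c) If $\pi$ is supported on commuting tuples, then $(\alpha(g)g^{-1})^{(m+1)}$ is supported on collinear tuples for every $g\in G$.*

*(d) If $m\ge2$, then $\pi(O^m)=0$ for every clopen set $O\subset F$.*

*Proof.* Note that $\alpha(t)t^{-1}\in L_{m+1}$. If $u_x,u_y\in L_k$ with $k\le m$, then $\alpha(w)=w$ gives $(1-x)u_x^{(k)}+x(1-y)u_y^{(k)}=0$. Now (F2) and induction prove (a).

In degree $m+1$, the equation $\alpha(w)=w$ reads
$$(1-x)u_x^{(m+1)}+x\big(\pi\otimes[1]-[1]\otimes\pi\big)+x(1-y)u_y^{(m+1)}=0.\tag{7}$$
Integrating left-invariant functions against (7) gives (b).

For (c), multiply (7) by a left-invariant locally constant function vanishing on the collinear tuples. The middle term disappears. By (F2), the function then annihilates $u_x^{(m+1)}$ and $u_y^{(m+1)}$. This proves (c) for $g=x,t,y$. The general case follows because $g\mapsto(\alpha(g)g^{-1})^{(m+1)}$ is a crossed homomorphism for left translation.

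For (d), the substitution $[g]\mapsto1_O(g)\,s$ maps $L$ into $(1+s)^{\mathbb Z_p}\subset\mathbb Z_p[[s]]$. The image of $u$ has no linear term, so it equals $1$. Its coefficient of $s^m$ is $\pi(O^m)$. ∎

Suppose now that $\alpha_1,\alpha_2$ satisfy the hypotheses of Theorem B and have order $\ge m\geq2$. We show that they have order $\ge m+1$. By Lemma 3(a), this proves the theorem.

### Step 1. Two linear equations

Consider automorphisms $\delta$ that are the identity modulo $L_{m+1}$ and conjugate $t$ by an element $u(\delta)\in L_m$. This element is unique, since $L_2\cap\langle t\rangle=1$.

We have $u(\delta\delta')=\delta(u(\delta'))\,u(\delta)$, and $\delta-\mathrm{id}$ raises Magnus degree by at least $m$. Since $2m\ge m+2$, both $u(\delta)^{(m)}$ and $u(\delta)^{(m+1)}$ are additive in $\delta$.

Put $d=T_b^{-1}(v_b)$. Then $T_b^{-1}(t)=dtd^{-1}$ and $T_b(t)=v_b^{-1}tv_b$, which gives
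$$u(T_b\delta T_b^{-1})=T_b\big(\delta(d)d^{-1}\big)\cdot S_b\big(u(\delta)\big).\tag{8}$$

Set $b_1=x$ and $b_2=xy$. Equation (2) can be rewritten as
$$(T_{b_1}\alpha_1T_{b_1}^{-1})(T_{b_2}\alpha_2T_{b_2}^{-1})=\alpha_1\alpha_2 .$$
Put $\mu_k=u(\alpha_k)^{(m)}$ and $\mu_k'=u(\alpha_k)^{(m+1)}$. By (6) and (8),
$$\sum_{k=1}^2(\operatorname{Ad}b_k-1)\mu_k=0,\tag{9}$$
$$\sum_{k=1}^2(\operatorname{Ad}b_k-1)\mu_k'+\sum_{i=1}^{m+1}\sum_{k=1}^2\kappa_i(b_k)\mu_k+\varepsilon=0.\tag{10}$$
Here $\varepsilon$ is a sum of right translates of measures of the form $(\alpha_k(d)d^{-1})^{(m+1)}$. We must show that $\mu_1=\mu_2=0$.

### Step 2. Localization

Let $F$ act on $Y=F^m$ by conjugation, and put $\mathbb T=\mathbb Q_p/\mathbb Z_p$. A *cocycle* is a locally constant map $\chi:F\times Y\to\mathbb T$ with
$$\chi(bb',\mathbf g)=\chi(b,{}^{b'}\mathbf g)+\chi(b',\mathbf g).$$
For an invariant clopen set $V\subset Y$, put
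$$\langle\chi\rangle_V=\sum_{k=1}^2\int_V\chi(b_k,\mathbf g)\,d\mu_k(\mathbf g).$$
Call $\chi$ *null* if $\langle\chi\rangle_V=0$ for all such $V$. By (9), every coboundary $d\varphi(b,\mathbf g)=\varphi({}^b\mathbf g)-\varphi(\mathbf g)$ is null.

**Lemma 4.** *Let $\Omega\subset Y$ be open and invariant. Suppose that, for each $\mathbf g\in\Omega$, every character $\operatorname{Stab}(\mathbf g)\to\mathbb T$ is the restriction of $\chi(\cdot,\mathbf g)$ for some null cocycle $\chi$. Then $\mu_1$ and $\mu_2$ vanish on $\Omega$.*

*Proof.* Let $\chi$ be any cocycle and let $\mathbf g\in\Omega$. Choose a null cocycle $\chi'$ that agrees with $\chi$ on $\operatorname{Stab}(\mathbf g)\times\{\mathbf g\}$. The function $\varphi({}^b\mathbf g)=(\chi-\chi')(b,\mathbf g)$ is well defined on the orbit of $\mathbf g$. Extend it to a locally constant function on $Y$.

The points $\mathbf h$ at which $(\chi-\chi'-d\varphi)(\cdot,\mathbf h)$ vanishes identically form an invariant clopen neighbourhood of $\mathbf g$. For every invariant clopen $V$ inside this neighbourhood, $\langle\chi\rangle_V=0$. By compactness, $\langle\chi\rangle_V=0$ for every invariant clopen $V\subset\Omega$.

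Finally, the functions $\chi(b_1,\cdot)$ and $\chi(b_2,\cdot)$ can be prescribed arbitrarily. This is because they generate a finite $p$-primary $F$-module, and $F$ is free pro-$p$ on $b_1,b_2$. Hence $\mu_1|_V=\mu_2|_V=0$. ∎

Non-commuting tuples have trivial stabilizer by (F1). So Lemma 4 shows that **$\mu_1$ and $\mu_2$ are supported on commuting tuples.**

For $0\le l\le m+1$, let $C_l\subset F^{m+1}$ be the set of $(h_1,\dots,h_{m+1})$ such that $(h_0=1,h_1,\dots,h_{m+1})$ becomes collinear when $h_l$ is deleted. These sets are closed and invariant under conjugation. For $l\geq1$, the measure $\kappa_l(b_k)\mu_k$ is supported on $C_l$. By Lemma 3(c), $\varepsilon$ is supported on $C_0$.

### Step 3. The self-intersection obstruction

Define two closed invariant subsets of $Y$:

* $Y_{\rm per}$ is the union of the conjugates of $\langle c\rangle^m$, for $c\in\{x,y,xy\}$.
* $Y_{\rm deg}$ is the set of tuples for which at least $m$ of the $m+1$ elements $1,g_1,\dots,g_m$ are equal.

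We check the hypothesis of Lemma 4 for $\Omega=Y\setminus(Y_{\rm per}\cup Y_{\rm deg})$.

Only commuting tuples $\mathbf g\in\Omega$ need attention. The stabilizer of such a tuple is a maximal procyclic subgroup $Z=\langle\gamma\rangle$, with $\gamma$ not peripheral. Write $g_l=\gamma^{s_l}$, put $s_0=0$, and choose $i\in\{1,\dots,m\}$ with $s_i\ne s_{i-1}$.

Let $\psi:F\to\mathbb T$ be any locally constant function that is $Z$-bi-invariant and zero on $Z$. Let $N\subset F^{m+1}$ be the compact set of all conjugates of the tuples
$$(g_1,\dots,g_{i-1},h,g_i,\dots,g_m),\qquad h\in F.$$
Give each conjugate of this tuple the value $\psi(h)$. This defines a locally constant invariant function on $N$, because $\operatorname{Stab}(\mathbf g)=Z$.

This function vanishes on $N\cap C_l$ for every $l\ne i$. Indeed, since $\mathbf g\notin Y_{\rm deg}$, deleting one of $1,g_1,\dots,g_m$ leaves two distinct elements of $Z$. Collinearity then forces $h\in Z$.

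The orbit space of $F^{m+1}$ is profinite. So our function extends to an invariant locally constant function $\xi:F^{m+1}\to\mathbb T$ that vanishes on all $C_l$ with $l\ne i$. Define
$$\chi(b,\mathbf h)=\int\xi\;d\big(\kappa_i(b)[\mathbf h]\big).$$
By (4), $\chi$ is a cocycle.

We claim that $\chi$ is null. Let $V\subset Y$ be invariant and clopen, and let $\operatorname{del}_i:F^{m+1}\to Y$ delete the $i$-th entry. Integrate the invariant function $\xi\cdot(1_V\circ\operatorname{del}_i)$ against (10). The first sum contributes zero by invariance. The term $\varepsilon$ and the terms $\kappa_l$ with $l\neq i$ contribute zero because of their supports. What remains is $\langle\chi\rangle_V=0$.

By (5), the value of $\chi$ on a generator of the stabilizer is
$$\chi(\gamma^{-1},\mathbf g)=(s_i-s_{i-1})\int\psi\;d\eta(\gamma,\gamma).\tag{11}$$
The allowed functions $\psi$ are exactly the continuous characters of
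$$Q=R\big/\big(\mathbb Z_p+(\gamma-1)R+R(\gamma-1)\big)=M(Z\backslash F/Z)\big/\mathbb Z_p[Z].$$
This module is torsion-free, being isomorphic to the module of measures of total mass zero on $Z\backslash F/Z$.

Since $\eta(\gamma,\gamma)\in I$, Proposition 1 shows that its class in $Q$ is nonzero. So $(s_i-s_{i-1})\eta(\gamma,\gamma)$ generates a copy of $\mathbb Z_p$ in $Q$. By Pontryagin duality, (11) takes every value in $\mathbb T$ as $\psi$ varies.

Lemma 4 now shows that **$\mu_1$ and $\mu_2$ are supported on $Y_{\rm per}\cup Y_{\rm deg}$.**

### Step 4. Degenerate tuples

Let $O\subset F$ be a clopen set of non-peripheral elements. In particular, $1\notin O$. Since $m\ge2$, the restriction of $\mu_k$ to $O^m$ is supported on the diagonal. Lemma 3(d), applied to all clopen subsets of $O$, shows that this restriction is zero.

Every point of $Y_{\rm deg}\setminus Y_{\rm per}$ is carried by a power of $r$ to a tuple $(\gamma,\dots,\gamma)$ with $\gamma$ not peripheral. By Lemma 3(b), **$\mu_1$ and $\mu_2$ are supported on $Y_{\rm per}$.** They have total mass zero, by Lemma 3(d).

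### Step 5. Peripheral tuples

Let $E$ and $E_c$ be the modules of measures of total mass zero on $Y_{\rm per}$ and on $\langle c\rangle^m$, respectively. By (F1), the surjection
$$\bigsqcup_{c\in\{x,y,xy\}}F/\langle c\rangle\times\langle c\rangle^m\longrightarrow Y_{\rm per}$$
is injective away from the fibre over $(1,\dots,1)$. Hence $E=\bigoplus_c\operatorname{Ind}_{\langle c\rangle}^FE_c$, where $c$ acts trivially on $E_c$.

By (9), the element $\sum_k(b_k-1)\otimes\mu_k$ lies in $H_1(F,E)=\ker(I\otimes_RE\to E)$. By Shapiro's lemma, it equals $\sum_c(c-1)\otimes\nu_c$ for some $\nu_c\in E_c$. Since $y-1=(xy-1)-(x-1)y$, this means
$$\mu_1=\nu_x-\nu_y,\qquad\mu_2=\nu_{xy}+\nu_y .$$

Set $x=1$. The image of $u(\alpha_k)$ centralizes $t$ and lies in the commutator subgroup, so it is trivial. By naturality of the Magnus expansion, $\mu_1$ and $\mu_2$ push forward to zero on $\langle y\rangle^m$. This push-forward kills $E_x$ and is injective on each of $E_y$ and $E_{xy}$. Thus $\nu_y=0$, and then $\nu_{xy}=0$.

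Setting $y=1$ in $\alpha_1$ gives $\nu_x=0$ in the same way. Therefore $\mu_1=\mu_2=0$, and Theorem B is proved. ∎

## 6. Proof of Theorem A

### The Jacobian controls the first order

**Lemma 5.** *If $\alpha$ is special of order $\ge1$ and $j(\alpha)=0$, then $\alpha$ has order $\ge2$.*

*Proof.* Let $\tau=t-1$, let $\mathfrak t\subset U_3$ be the closed ideal it generates, and let $\pi=u^{(1)}\in R$. By Lemma 3(a), $\alpha(x)-x$ and $\alpha(y)-y$ lie in $\mathfrak t^2$. Also,
$$\alpha(t)-t\equiv(u-1)\tau-\tau(u-1)\pmod{\mathfrak t^3},\qquad u-1\equiv\int g\tau g^{-1}\,d\pi(g)\pmod{\mathfrak t^2}.$$
The derivatives $\partial_x$ and $\partial_y$ preserve the powers of $\mathfrak t$, while $\partial_t$ lowers them by at most one. So the Jacobian matrix is the identity modulo $\mathfrak t$. Modulo $\mathfrak t^2$, only its $(t,t)$ entry contributes to $j(\alpha)$, and
$$j(\alpha)\equiv(u-1)-\tau\,\partial_tu\equiv\tau\big(\pi(F)-\pi\big).$$
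The map $v\mapsto\tau v$ identifies $U$ with the space of cyclic series having exactly one letter $\tau$. So $j(\alpha)=0$ forces $\pi$ to be a scalar $s\in\mathbb Z_p$. Replace $u$ by $ut^{-s}\in L_2$. ∎

### Normalization

Let $(1,f)\in\mathrm{KV}_p$. Choose $a_2\in F$ such that $\phi=\operatorname{Ad}(a_2)\phi_{1,f}$ fixes $xy$. Since $\phi_{1,f}$ is the identity modulo $[F,F']$, the element $a_2$ is a power of $xy$ modulo $F'$. We may therefore choose $a_2\in F'$. With $a_1=a_2f$, we have
$$\phi(x)={}^{a_1}x,\qquad\phi(y)={}^{a_2}y,\qquad\phi(xy)=xy,\qquad a_1,a_2\in F'.$$

Take the series $h_i$ without constant or linear terms. On setting $x=1$ or $y=1$, the Jacobian matrix of $\phi$ becomes triangular with diagonal entries $1$. Hence $h_1=h_2=-h_3=:h$, and
$$j(\phi)=h(x)+h(y)-h(xy).\tag{12}$$

### Cabling

For a block $J$ of consecutive indices, let $X_J$ be the ordered product of the corresponding generators of $F_n$. Define the following automorphisms, each fixing the generators not mentioned:

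* $D_J$ conjugates the generators in $J$ by $X_J^{-1}$.
* For adjacent blocks $J,K$, the automorphism $\phi^{J,K}$ conjugates the generators in $J$ by $a_1(X_J,X_K)$ and those in $K$ by $a_2(X_J,X_K)$.

Say that an automorphism is *supported on $J$* if it preserves $\langle X_i:i\in J\rangle$ and fixes $X_J$ and all generators outside $J$. Such an automorphism commutes with $D_J$, $\phi^{J,K}$ and $\phi^{K,J}$.

In $G$ we have $A=D_{12}$ and $B=D_{23}$. Put
$$\phi_{\rm l}=\phi^{12,3}\phi^{1,2},\qquad\phi_{\rm r}=\phi^{1,23}\phi^{2,3}.$$
Then $\phi_{\rm l}$ commutes with $A$, and $\phi_{\rm r}$ commutes with $B$.

Let $\sigma$ be the half twist $(x,t,y)\mapsto(t,t^{-1}xt,y)$. Then $\sigma^2=A$, and the lantern relation holds:
$$AB\cdot\sigma B\sigma^{-1}=\operatorname{Ad}(w^{-1}).\tag{13}$$
Define three special automorphisms
$$\Psi_1=T_{a_1}\phi_{\rm l},\qquad\Psi_2=T_{a_2}\phi_{\rm r},\qquad\Psi_3=\sigma\phi_{\rm r}\sigma^{-1}.$$

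**Proposition 6.** $\Psi_1=\Psi_2=\Psi_3$.

*Proof.* We apply Theorem B to $\alpha_1=\Psi_1^{-1}\Psi_2$ and $\alpha_2=\Psi_2^{-1}\Psi_3$. We use repeatedly that $a_i(g,1)=a_i(1,g)=1$.

*Equation (2).* By (13), $\Psi_3$ commutes with $AB$. Hence
$$\Psi_1A\Psi_1^{-1}\cdot\Psi_2B\Psi_2^{-1}=T_{\phi(x)}T_{\phi(y)}=AB=\Psi_3AB\Psi_3^{-1}.$$
Multiplying by $\Psi_1^{-1}$ on the left and by $\Psi_3$ on the right gives (2).

*The two quotients.* On setting $x=1$, the twist $A$ becomes trivial, and hence so do $T_{a_1}$ and $T_{a_2}$. All three $\Psi_i$ then become $\phi$ on $\langle t,y\rangle$. On setting $y=1$, the twist $B$ becomes trivial, and both $\Psi_1$ and $\Psi_2$ become $\phi$ on $\langle x,t\rangle$.

*Order at least one.* All three $\Psi_i$ induce $\phi$ on $G/L$. Modulo $L$, the elements by which $\phi_{\rm l}$, $\phi_{\rm r}$, $T_b$ and $\Psi_3$ conjugate $t$ are $a_1$, $a_2$, $b^{-1}$ and $1$, respectively. So each $\Psi_i$ conjugates $t$ by an element of $L$. The same holds for $\alpha_1$ and $\alpha_2$, which are moreover trivial on $G/L$. By (F1), their conjugators of $x$ and $y$ can be chosen in $L$.

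*Order at least two.* In the basis $(xt,y,t)$, the Jacobian matrix of $\phi^{12,3}$ is block triangular. Its diagonal blocks are the Jacobian matrix of $\phi$ evaluated at $(xt,y)$ and the group element $a_1(xt,y)$. By (12),
$$j(\phi^{12,3})=h(xt)+h(y)-h(w).$$
Together with (1), this gives
$$j(\phi_{\rm l})=H:=h(x)+h(t)+h(y)-h(w).$$
Likewise $j(\phi_{\rm r})=H$. The class $H$ is fixed by $\sigma$ and by all special automorphisms, and $j(\sigma)=j(T_b)=0$. So $j(\Psi_i)=H$ for all $i$, and $j(\alpha_1)=j(\alpha_2)=0$. Lemma 5 gives order $\geq2$. ∎

### The pentagon equation

The equality $\Psi_1=\Psi_2$ says that $T_f\phi_{\rm l}=\phi_{\rm r}$. We pass from this to the pentagon as in [AT].

A triple of conjugators $(u_1,u_2,u_3)$ in $F_3$ can be cabled along consecutive blocks $J,K,N$: conjugate the $i$-th block by $u_i(X_J,X_K,X_N)$. Cabling respects composition. The automorphisms $T_f$, $\phi_{\rm l}$ and $\phi_{\rm r}$ have conjugators in $[F_3,F_3]$, and such conjugators are unique. We obtain
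$$f^{J,K,N}\,\phi^{JK,N}\phi^{J,K}=\phi^{J,KN}\phi^{K,N},\qquad\text{where } f^{J,K,N}=f(D_{JK},D_{KN}).$$

Apply this identity in $\operatorname{Aut}F_4$, together with the commutation rule for automorphisms supported on a block. Left multiplication by either
$$f^{2,3,4}f^{1,23,4}f^{1,2,3}\qquad\text{or}\qquad f^{1,2,34}f^{12,3,4}$$
carries $\phi^{123,4}\phi^{12,3}\phi^{1,2}$ to $\phi^{1,234}\phi^{2,34}\phi^{3,4}$. Therefore
$$f(D_{12},D_{234})f(D_{123},D_{34})=f(D_{23},D_{34})f(D_{123},D_{234})f(D_{12},D_{23}).\tag{14}$$

The $D_J$ are the images of the full twists under the Artin representation of the pro-$p$ pure braid group $P_n$. This representation is faithful. Indeed, by induction on $n$, an element of its kernel is a pro-$p$ word in $x_{1n},\dots,x_{n-1,n}$. Its conjugator of $X_n$, taken modulo $X_n$, recovers that word.

So (14) holds in $P_4$, where $D_{123}=x_{12}x_{13}x_{23}$ and $D_{234}=x_{23}x_{24}x_{34}$. Since $f\in F'$, a factor commuting with both arguments can be dropped from either argument. This turns (14) into (III).

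### The other two equations

The homomorphism of braid groups $B_4\to B_3/\text{centre}$ given by $\sigma_1,\sigma_3\mapsto\sigma_1$ and $\sigma_2\mapsto\sigma_2$ induces a map $P_4\to F$ with
$$D_{12},D_{34}\mapsto x,\qquad D_{23}\mapsto y,\qquad D_{123},D_{234}\mapsto1 .$$
It turns (14) into (I).

Finally, setting $y=1$ in $\Psi_1=\Psi_3$ shows that $\sigma$ commutes with $\phi^{1,2}$, and hence with $\phi_{\rm l}$. So
$$T_{a_1}\phi_{\rm l}=\sigma T_f\phi_{\rm l}\sigma^{-1}=\sigma T_f\sigma^{-1}\phi_{\rm l}.$$
By (13), $\sigma T_f\sigma^{-1}=T_{f(x,z)}$. Since $T$ is injective, $a_1=f(x,z)$.

The half twist of $F$ sends $x$ to $y$, fixes $z$, and commutes with $\phi$. It therefore sends $a_1$ to $a_2$, so $a_2=f(y,z)$. Now $a_1=a_2f$ reads
$$f(x,z)=f(y,z)f(x,y).$$
Together with (I), this is (II). Thus $(1,f)\in\mathrm{GT}_p$, and Theorem A follows. ∎
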